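\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[left=1.2in,right=1.2in,top=1.4in,bottom=1.4in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\uE}{\underline{E}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\fillrad}{FillRad}
\DeclareMathOperator{\dv}{div}
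\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\PD}{PD}

\begin{document}

\title{Filling Radius, $KO$-homology and Positive Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equivariant $KO$-homology class of the Dirac operator on a regular cover of a closed spin $n$-manifold with scalar curvature at least $\sigma^2$ vanishes at scale $C_n/\sigma$. Thus the obstruction to positive scalar curvature predicted by the strong Novikov conjecture holds integrally for every fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the following conjecture, which goes back to Gromov and Lawson \cite{GL} and Rosenberg \cite{Ros}.

\begin{conjecture}\label{conj}
Let $M^n$ be a closed connected spin manifold with fundamental group $\Gamma$. If $M$ admits a metric of positive scalar curvature, then the class of its Dirac operator vanishes in $KO_n^\Gamma(\uE\Gamma)$.
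\end{conjecture}

Here $\uE\Gamma$ is the universal space for proper actions \cite{BCH}. If $\Gamma$ is torsion free, then $KO^\Gamma_n(\uE\Gamma)=KO_n(B\Gamma)$, and the conjecture says that all higher $\alpha$-invariants of $M$ vanish, including the torsion ones. The Lichnerowicz formula shows that the image of the Dirac class under the assembly map
\[
\mu\colon KO_n^\Gamma(\uE\Gamma)\longrightarrow KO_n(C_r^*(\Gamma;\R))
\]
is zero \cite{Ros}. So Conjecture \ref{conj} holds whenever $\Gamma$ satisfies the strong Novikov conjecture, that is, whenever $\mu$ is injective. To our knowledge, all earlier proofs of the integral statement need some hypothesis of this kind on $\Gamma$.

Wang, Xie, Yu and Zhu \cite{WXYZ} studied a quantitative form of the problem. For a complete noncompact spin manifold with bounded geometry, finite asymptotic dimension and $\Sc\geq\sigma^2>0$, they showed that the Dirac class vanishes rationally in a nerve complex. The scale of the nerve depends on $\sigma$, the asymptotic dimension and its control function, and it bounds the rational filling radius. More recently, OpenAI proved Gromov's Urysohn width and filling radius conjectures \cite{OAwidth} and the rational inessentiality of closed manifolds with positive scalar curvature \cite{OAiness}, with no spin assumption. These theorems control the ordinary fundamental class. The rational part of Conjecture \ref{conj}, the vanishing of the higher $\widehat A$-genera, is the subject of the preprint \cite{HA}, and we claim no novelty for it.

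We prove Conjecture \ref{conj} for all groups, integrally, and at a scale that depends only on the dimension and the curvature bound.

\begin{theorem}\label{thm:main}
For each $n\geq2$ there is a constant $C_n$ with the following property. Let $(M^n,g)$ be a closed connected spin manifold with $\Sc_g\geq\sigma^2$, where $\sigma>0$. Let $\tM\to M$ be a regular cover with deck group $\Gamma$, and let $D$ be the Dirac operator of $\tM$. Then
\[
\Phi_*[D]=0\quad\text{in }KO^\Gamma_n(P_r),\qquad r=C_n/\sigma,
\]
where $\Phi\colon\tM\to P_r$ is the canonical map to the Rips complex at scale $r$. In particular, Conjecture \ref{conj} holds, and
\[
\fillrad_{KO}(M)\leq C_n/\sigma .
\]
\end{theorem}

The map $\Phi$ and the filling radius in $KO$-homology are defined in Section \ref{sec:filling}. Theorem \ref{thm:main} supplies the missing converse to the existence theorems of Stolz, Rosenberg--Stolz and Jung. Fix a simply connected closed spin $8$-manifold $\mathcal B$ with $\widehat A(\mathcal B)=1$. One says that $M$ \emph{stably} admits positive scalar curvature if $M\times\mathcal B^k$ admits it for some $k\geq0$.

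\begin{corollary}\label{cor}
Let $\Gamma$ be a finitely presented group, and let $M^n$ denote a closed connected spin manifold with fundamental group $\Gamma$.
\begin{enumerate}
\item $M$ stably admits positive scalar curvature if and only if its Dirac class vanishes in $KO_n^\Gamma(\uE\Gamma)$.
\item Suppose that $n\geq5$ and that $\Gamma$ has cohomological dimension at most $n+4$. Then $M$ admits positive scalar curvature if and only if its Dirac class vanishes in $KO_n(B\Gamma)$.
\item Suppose that $\Gamma$ is torsion free. Then the stable Gromov--Lawson--Rosenberg conjecture for $\Gamma$ is equivalent to the injectivity of $\mu$ in all degrees.
\end{enumerate}
\end{corollary}

The conjecture in (3) asserts that every such $M$ with vanishing index in $KO_n(C^*_r(\Gamma;\R))$ stably admits positive scalar curvature. Some bound on the cohomological dimension is needed in (2), by the examples of Dwyer, Schick and Stolz \cite{DSS}.

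We now describe the proof. As in \cite{WXYZ}, positive scalar curvature kills the pairing of $D$ with a bundle pulled back by a map with small Lipschitz constant. In \cite{WXYZ} that map comes from finite asymptotic dimension. Here we obtain it by enlarging the metric, with a version of the stretching method of \cite{OAwidth}. Stretching treats the coordinates of $P_r$ one after another. It therefore depends on an ordering and destroys the symmetry under $\Gamma$. In \cite{OAvol} symmetry is restored by averaging over a probability space, which gives information with real coefficients.

Instead, we make the stretching canonical and continuous, and carry it out in families over a free $\Gamma$-space. The curvature lost does not depend on the number of functions stretched, so the scale $r$ does not depend on the parameter space. The Poincar\'e dual of $\Phi_*[D]$ then pulls back to the index of an invertible family on every cocompact free $\Gamma$-space. This use of families is related to the descent principle for the Novikov conjecture \cite{CP}. When $\Gamma$ has torsion, free $\Gamma$-spaces see only a completion of equivariant $KO$-theory. However, the Dirac class is killed by a power of the augmentation ideal, and the completion map is injective on such classes.

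Section \ref{sec:filling} recalls the filling radius and reduces Theorem \ref{thm:main} to a statement about free $\Gamma$-spaces. Section \ref{sec:stretch} contains the stretching construction. Theorem \ref{thm:main} and Corollary \ref{cor} are proved in Section \ref{sec:main}. The appendix solves the elliptic equation used in Section \ref{sec:stretch}.

\section{Filling radius in $KO$-homology}\label{sec:filling}

Throughout, $M$, $\tM$, $\Gamma$ and $\sigma$ are as in Theorem \ref{thm:main}, and $g$ also denotes the lifted metric. For a proper cocompact $\Gamma$-space $P$, we write $KO^\Gamma_*(P)$ and $KO_\Gamma^*(P)$ for Kasparov's real equivariant $K$-homology and representable $K$-theory \cite{Kas}. If the action is free, these are the ordinary groups of $P/\Gamma$. The Clifford-linear Dirac operator defines a class $[D]\in KO_n^\Gamma(\tM)$.

\subsection{Rips complexes and filling radius}

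Let $\Lambda\subset\tM$ be the preimage of a finite subset of $M$, chosen so that the balls $B(y,1/\sigma)$, $y\in\Lambda$, cover $\tM$. The Rips complex $P_r$ has a simplex for each subset of $\Lambda$ of diameter at most $r$. It is locally finite, and $\Gamma$ acts on it properly and cocompactly.

Let $r\geq4/\sigma$. For $x\in\tM$, let $\Delta_x$ be the simplex spanned by $\Lambda\cap B(x,r/2)$. An equivariant partition of unity gives a $\Gamma$-map
\[
\Phi\colon\tM\to P_r,\qquad \Phi(x)\in\Delta_x .
\]
Any two such maps are linearly homotopic, and we call any of them the canonical map.

\begin{definition}[cf.\ \cite{Gro}]
Let $\Psi\colon M\to L^\infty(M)$, $\Psi(x)=d(x,\cdot)$, be the Kuratowski embedding. We define $\fillrad_{KO}(M)$ to be the infimum of all $R$ such that the $KO$-fundamental class of $M$ vanishes in the $R$-neighborhood of $\Psi(M)$.
\end{definition}

The top component of the Pontryagin character of this class is $[M]$. Hence $\fillrad_{\Q}(M)\leq\fillrad_{KO}(M)$.

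\begin{lemma}\label{lem:consequences}
Suppose that $\Phi_*[D]=0$ in $KO_n^\Gamma(P_r)$. Then $[D]$ maps to zero in $KO^\Gamma_n(\uE\Gamma)$. If $\Gamma$ is trivial, then $\fillrad_{KO}(M)\leq r$.
\end{lemma}

\begin{proof}
Since $P_r$ is a proper $\Gamma$-space, the classifying map of $\tM$ factors through $\Phi$ up to $\Gamma$-homotopy. If $\Gamma$ is trivial, extend $\Psi|_\Lambda$ affinely to $P_r$. The extension takes values in the closed $r$-neighborhood of $\Psi(M)$. Its composition with $\Phi$ is linearly homotopic to $\Psi$ inside that neighborhood.
\end{proof}

\subsection{Poincar\'e duality}

We first replace $P_r$ by a manifold. Compare \cite{BHS} for a similar construction.

\begin{lemma}\label{lem:model}
There are a group $G=SU(k)$ and a smooth manifold $Y$ with commuting free proper actions of $G$ and $\Gamma$, with the following properties.
\begin{enumerate}
\item $Q=Y/\Gamma$ is a closed manifold.
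\item $N=Y/G$ has a $\Gamma$-invariant spin structure, and $d=\dim N$ is divisible by $8$.
\item There is a $\Gamma$-map $\iota\colon P_r\to N$ with a left inverse up to $\Gamma$-homotopy. Locally, $\iota$ is a smooth function of finitely many barycentric coordinates.
\end{enumerate}
\end{lemma}

\begin{proof}
By L\"uck and Oliver \cite[Section 2]{LO}, a finite proper $\Gamma$-CW complex carries a complex $\Gamma$-vector bundle whose fibers are nonzero multiples of the regular representations of the stabilizers. Take such a bundle on $P_r$ and add the inverse of its determinant. Let $Y_0\to P_r$ be the resulting principal $SU(k)$-bundle. The stabilizers act faithfully on the fibers, so $\Gamma$ acts freely on $Y_0$.

The quotient $Q_0=Y_0/\Gamma$ is a finite $G$-CW complex. It is therefore a $G$-retract of an open subset $O$ of an orthogonal representation $W$. By adding trivial summands, we may assume that $\dim W-\dim G$ is divisible by $8$. Choose a smooth invariant function $\vartheta$ on $W$ that is positive on $Q_0$, has $0$ as a regular value, and has $\{\vartheta\geq0\}$ compact and contained in $O$. Put
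\[
Q=\{(w,\tau)\in W\oplus\R:\tau^2=\vartheta(w)\}.
\]
This closed $G$-manifold retracts equivariantly onto a copy of $Q_0$. Let $Y\to Q$ be the pullback of the covering $Y_0\to Q_0$. The action of $G$ on $Y$ is free, since $Y$ maps equivariantly to $Y_0$. Thus $N=Y/G$ is a proper cocompact $\Gamma$-manifold that retracts onto $P_r=Y_0/G$.

There is an isomorphism of $\Gamma$-vector bundles
\[
TN\oplus(Y\times_G\mathfrak g)\oplus\R\cong Y\times_G(W\oplus\R).
\]
As $G$ is simply connected, its orthogonal representations lift to the spin groups. This proves (2).

Finally, give $N$ an invariant metric. Take a fine invariant partition of unity on $P_r$ that is smooth in the barycentric coordinates. Riemannian centers of mass with these weights replace the inclusion $P_r\to N$ by a nearby map $\iota$ as in (3).
\end{proof}

Fix $\rho>0$ smaller than the injectivity radius of $N$. Let $S_p=T_pN\cup\{\infty\}$, regarded as a round sphere. Compose $\exp_p^{-1}$ with a fixed smooth $O(d)$-equivariant collapse map of degree one. This gives a smooth equivariant map
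\[
c(p,\cdot)\colon N\to S_p,\qquad c(p,p')=\infty\quad\text{if }d(p,p')\geq\rho .
\]
Pulling back the Thom class of $TN$ by $c$ gives Kasparov's local Bott element $\Theta$, the Thom class of the diagonal in $N\times N$. By Kasparov's duality theorem \cite[Section 4]{Kas}, the slant product
\[
\PD\colon KO_n^\Gamma(N)\longrightarrow KO_\Gamma^{-n}(N),\qquad
\PD(\alpha)=\Theta\otimes_{C_0(N)}\alpha,
\]
is an isomorphism. It is linear over $KO^0_\Gamma(N)$, because $\Theta$ is supported near the diagonal.

\subsection{Reduction to free actions}

\begin{proposition}\label{prop:detect}
Let $f\colon\tM\to N$ be a $\Gamma$-map, and put $\xi=\PD(f_*[D])$. Suppose that $\pi^*\xi=0$ for every free proper cocompact $\Gamma$-space $Z$ and every $\Gamma$-map $\pi\colon Z\to N$. Then $f_*[D]=0$.
\end{proposition}

\begin{proof}
Since both actions on $Y$ are free, we have $KO^*_\Gamma(N)=KO^*_G(Q)$. In each degree this is a finitely generated abelian group, and it is a module over the noetherian ring $RO(G)$. Let $I\subset RO(G)$ be the augmentation ideal, and let $E_j$ be the $j$-fold join of $G$.

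The group $\Gamma$ acts freely, properly and cocompactly on $Z_j=Y\times_GE_j$, and the quotient is $Q\times_GE_j$. By hypothesis, $\xi$ vanishes in $KO^{-n}(Q\times_GE_j)$ for all $j$. The real Atiyah--Segal completion theorem \cite[Section 7]{AS} states that the natural maps
\[
KO_G^*(Q)/I^jKO_G^*(Q)\longrightarrow KO^*(Q\times_GE_j)
\]
form an isomorphism of pro-groups. Hence $\xi\in\bigcap_jI^jKO_G^{-n}(Q)$. By Krull's intersection theorem, $\xi=e\xi$ for some $e\in I$.

On the other hand, $\Gamma$ acts freely on $\tM$. So $f^*e$ is an element of rank zero in $KO^0_\Gamma(\tM)=KO^0(M)$, and $(f^*e)^{n+1}=0$. Therefore
\[
\xi=e^{n+1}\xi=\PD\bigl(f_*([D]\cap(f^*e)^{n+1})\bigr)=0. \qedhere
\]
\end{proof}

\section{Lipschitz control by stretching}\label{sec:stretch}

Let $C_b^\infty$ denote the Fr\'echet space of tensors on $\tM$, of a given type, all of whose covariant derivatives with respect to $g$ are bounded. A pair $(h,t)$ consisting of a metric and a function is \emph{admissible} if $h,t\in C_b^\infty$ and $h$ is bounded below by a positive multiple of $g$. We use Perelman's weighted scalar curvature \cite{Per} and the weighted divergence:
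\[
\cS(h,t)=\Sc_h+2\Delta_ht-|dt|_h^2,\qquad \dv_tV=\dv_hV-V(t).
\]
The aim of this section is the following statement.

\begin{proposition}\label{prop:stretch}
There is a constant $T=T(n)\geq1$ with the following property. Fix an integer $m\geq1$ and a number $\eta>0$. To every list of functions $f_1,\dots,f_m\in C_b^\infty$ with $|df_j|_g\leq\sigma/T$, one can assign an admissible pair $(h,t)$ and functions $f_1',\dots,f_m'\in C_b^\infty$ such that
\[
\cS(h,t)\geq\frac{\sigma^2}{2},\qquad |f_j'-f_j|\leq\frac25,\qquad |df_j'|_h\leq\eta .
\]
The assignment is continuous in $C_b^\infty$ and commutes with the action of $\Gamma$.
\end{proposition}

Note that $T$ depends on neither $m$ nor $\eta$. The mechanism is that of the local stretching theorem in \cite{OAwidth}. From there we take the threshold for the slope, the pressure depending on $t$, the reserve quadratic in $t$, and the telescoping trace. We need the canonical and continuous dependence on the data, so we give a complete proof. It uses an explicit pressure and no cutoffs.

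\subsection{Stretching in one direction}

Fix $a\in(0,1]$. Choose a smooth nondecreasing function $\omega\colon[0,\infty)\to[0,1]$ with $\omega(s)=a^2s^2$ for $s\leq1/4$ and $\omega(s)=1$ for $s\geq1/2$. Put
\[
\beta(s)=\int_0^s\frac{\omega(\tau)}{\tau}\,d\tau,\qquad v=e^{-\beta},\qquad
\varphi=\sqrt{1-v^2},\qquad J=\sqrt{\varphi^2+a^2}.
\]
The functions $\beta$, $J$, $\varphi/s$ and $(e^{2\beta}-1)/s^2$ are smooth functions of $s^2$, and $\varphi'>0$. Since $sv$ is constant for $s\geq1/2$, we have
\begin{equation}\label{eq:half}
sv\leq\tfrac12\quad\text{for all }s.
\end{equation}
For $t\geq1$ we also have
\begin{equation}\label{eq:beta}
\begin{aligned}
&\varphi^2\leq2\beta\leq a^2/16&&\text{if }s\leq1/4,\\
&(t+\beta)^2-t^2\leq30\,\varphi^2ts&&\text{if }s\geq1/4.
\end{aligned}
\end{equation}
To check the second line, suppose first that $\beta\leq1$. Then $\varphi^2\geq4\beta/5$, and the left side is at most $3t\beta\leq15\varphi^2ts$. If $\beta>1$, then $\varphi^2\geq4/5$ and $\beta^2\leq(1+\log4s)^2\leq8s$. So the left side is at most $3t\beta^2\leq30\varphi^2ts$.

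Given an admissible pair $(h,t)$ and $u\in C_b^\infty$, evaluate these functions at $s=|du|_h$ and set
\begin{equation}\label{eq:deform}
h'=h+\frac{e^{2\beta}-1}{s^2}\,du\otimes du,\qquad t'=t+\beta,\qquad V=\frac{\varphi}{s}\nabla u .
\end{equation}
The pair $(h',t')$ is admissible, and the measure $e^{-t}d\mathrm{vol}_h$ is unchanged. Where $s>0$, let $\nu=\nabla u/s$. Let $\II$ and $H$ be the second fundamental form and the mean curvature of the level sets of $u$ in the metric $h$. A dot denotes the derivative along $\nu$.

\begin{lemma}\label{lem:curv}
On the set $\{s>0\}$ we have
\[
\cS(h',t')-\cS(h,t)\geq\dot\varphi^2+\frac{\varphi^2H^2}{n-1}+(\dv_tV)^2+2V(\dv_tV).
\]
\end{lemma}

\begin{proof}
Write $h=e^{2\ell}du^2+h_u$, where $\ell=-\log s$. Let $\Sigma$ be a level set. The Gauss equation and the variation formula for $H$ give
\begin{align*}
\Sc_h&=\Sc_\Sigma-2\Delta_\Sigma\ell-2|\nabla^\Sigma\ell|^2-|\II|^2-H^2-2\dot H,\\
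\Delta_ht&=\ddot t+H\dot t+\Delta_\Sigma t+\langle\nabla^\Sigma\ell,\nabla^\Sigma t\rangle .
\end{align*}
For a vector field $X$, put $\mathcal Q(X)=(\dv_tX)^2+2X(\dv_tX)$. Since $\dv_t\nu=H-\dot t$, the two formulas combine to
\begin{equation}\label{eq:adm}
\cS(h,t)=\cS(h_u,t-\ell)-|\nabla^\Sigma\ell|^2-|\II|^2-\mathcal Q(\nu).
\end{equation}

The deformation \eqref{eq:deform} preserves $h_u$, $t-\ell$ and the operator $\dv_t$. It replaces $\nu$ by $v\nu$, $\II$ by $v\II$, and $\nabla^\Sigma\ell$ by $(1-\omega)\nabla^\Sigma\ell$. As $0\leq\omega\leq1$, equation \eqref{eq:adm} gives
\[
\cS(h',t')-\cS(h,t)\geq\varphi^2|\II|^2+\mathcal Q(\nu)-\mathcal Q(v\nu).
\]
For any function $k$, direct expansion gives
\[
\mathcal Q(k\nu)=k^2\mathcal Q(\nu)+2\,\nu(k^2)\dv_t\nu+\nu(\nu(k^2))-\dot k^2.
\]
Add this identity for $k=v$ and $k=\varphi$, and use $v^2+\varphi^2=1$. We obtain
\[
\mathcal Q(\nu)-\mathcal Q(v\nu)=\mathcal Q(V)+\dot\varphi^2+\dot v^2 .
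\]
The lemma follows, since $|\II|^2\geq H^2/(n-1)$.
\end{proof}

\subsection{The stretching equation}

Put $\varepsilon=1/40$ and $\delta=\varepsilon/(8n)$. For $|x|<1/10$ and $t\geq1$, define
\[
\zeta(x)=\frac{x}{(10^{-2}-x^2)^6},\qquad F(x,t)=tx+\frac{\zeta(x)}{t}.
\]
There is a numerical constant $C_0$ with $0<\zeta'\leq C_0(1+|\zeta|^{7/6})$. The weighted arithmetic--geometric mean inequality gives
\[
\frac{\zeta^2}{t^3}+\frac{\delta t^2}{2}\geq\Bigl(\frac\delta2\Bigr)^{5/12}|\zeta|^{7/6}\,t^{-11/12}.
\]
We may therefore fix $T=T(n)\geq\max\{2n,4/\delta\}$ such that
\begin{equation}\label{eq:T}
\frac{2\zeta'(x)}{t}\leq\frac{\zeta(x)^2}{t^3}+\delta t^2\qquad\text{for all }t\geq T,\ |x|<\tfrac1{10}.
\end{equation}

Given $\chi\in C_b^\infty$, consider the equation
\begin{equation}\label{eq:pde}
\dv_tV=J\,F(u-\chi,t).
\end{equation}
By Lemma \ref{lem:pde} in the appendix, it has a unique solution $u\in C_b^\infty$ with $\sup|u-\chi|<1/10$. The solution depends continuously on $(h,t,\chi)$.

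\begin{lemma}\label{lem:step}
Let $h_0\leq h$ be a smooth metric. Suppose that $t\geq T$ and $|d\chi|_{h_0}\leq1$, and let $u$ solve \eqref{eq:pde}. Then $|du|_{h'}\leq1/2$, and
\begin{equation}\label{eq:step}
\cS(h',t')-\varepsilon t'^2\geq\cS(h,t)-\varepsilon t^2-2\delta t^2\,(\tr_hh_0-\tr_{h'}h_0)-a^2t^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $|du|_{h'}=sv$, so the first claim is \eqref{eq:half}. On the interior of $\{s=0\}$ nothing changes. By continuity, it suffices to prove \eqref{eq:step} where $s>0$. There we put $b=|\nu|_{h_0}\leq1$ and note that
\[
|\dot\chi|\leq b,\qquad \tr_hh_0-\tr_{h'}h_0=\varphi^2b^2 .
\]
Write $\mathcal G=\cS(h',t')-\cS(h,t)$, $x=u-\chi$, and $j=\varphi^2/J^2\in[0,1]$.

Equation \eqref{eq:pde} reads $\varphi\dot t=\dot\varphi+\varphi H-JF$. Hence
\[
V(JF)=jJF\dot\varphi+\varphi JF_x(s-\dot\chi)+JF_t(\dot\varphi+\varphi H-JF).
\]
Insert this in Lemma \ref{lem:curv}, and complete the squares in $\dot\varphi$ and in $\varphi H$. This gives
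\begin{equation}\label{eq:G1}
\mathcal G\geq J^2\bigl[(1-j^2)F^2-2(1+j)FF_t-nF_t^2\bigr]+2\varphi JF_x(s-b).
\end{equation}
Now $F_t=x-\zeta/t^2$ and $FF_t=tx^2-\zeta^2/t^3$. Since $t\geq2n$, we have $nF_t^2\leq tx^2+\zeta^2/t^3$. So the bracket in \eqref{eq:G1} is at least
\[
\frac{\zeta^2}{t^3}-5tx^2\geq\frac{\zeta^2}{t^3}-\frac t{20}.
\]
Next, $F_x=t+\zeta'/t$. By \eqref{eq:T} and the inequality $\varphi J(b-s)_+\leq J^2$,
\[
2\varphi J\frac{\zeta'}{t}(s-b)\geq-J^2\frac{\zeta^2}{t^3}-\delta t^2J^2(b-s)_+ .
\]
The terms containing $\zeta$ cancel, and we are left with
\begin{equation}\label{eq:G2}
\mathcal G\geq2\varphi Jt(s-b)-\frac{J^2t}{20}-\delta t^2J^2(b-s)_+ .
\end{equation}

Suppose that $s\geq1/4$. Then $(b-s)_+\leq b^2$ and $2(s-b)\geq s-4b^2$. We also have $\varphi^2\leq\varphi J\leq J^2=\varphi^2+a^2$ and $4t\leq\delta t^2$. Thus \eqref{eq:G2} gives
\[
\mathcal G\geq\varphi^2ts-\frac{J^2t}{20}-2\delta t^2J^2b^2\geq\frac45\varphi^2ts-2\delta t^2\varphi^2b^2-a^2t^2 .
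\]
By \eqref{eq:beta}, $\varepsilon(t'^2-t^2)\leq\frac34\varphi^2ts$. This proves \eqref{eq:step} in this case.

Suppose that $s\leq1/4$. Then $J^2\leq2a^2$ and $\varepsilon(t'^2-t^2)\leq a^2t/100$, by \eqref{eq:beta}. So \eqref{eq:G2} gives
\[
\mathcal G-\varepsilon(t'^2-t^2)\geq-a^2(5t+2\delta t^2)\geq-a^2t^2 .
\]
This proves \eqref{eq:step} in the remaining case.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Proposition \ref{prop:stretch}]
Choose $a$ with $ma^2\leq\varepsilon/4$. We first describe one round of the construction. Let $(h_0,t_0)$ be admissible with $t_0\geq T$, and let $\chi_1,\dots,\chi_m\in C_b^\infty$ satisfy $|d\chi_j|_{h_0}\leq1$. Apply Lemma \ref{lem:step} to $\chi_1,\dots,\chi_m$ in turn, always with the background metric $h_0$. This produces increasing sequences $h_j$ and $t_j$, and functions $u_j$ with
\[
|u_j-\chi_j|<\tfrac1{10},\qquad |du_j|_{h_m}\leq\tfrac12 .
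\]
Sum the inequalities \eqref{eq:step}. The trace differences are nonnegative and add up to at most $n$, and $t_j\leq t_m$. Since $2\delta n+ma^2\leq\varepsilon/2$, we obtain
\[
\cS(h_m,t_m)-\tfrac12\varepsilon t_m^2\geq\cS(h_0,t_0)-\varepsilon t_0^2 .
\]

Now rescale, by applying a round to $\lambda^{-2}h_0$. We find that if $|d\chi_j|_{h_0}\leq1/\lambda$, then one round gives $|u_j-\chi_j|<1/10$, $|du_j|_{h_m}\leq1/(2\lambda)$, and
\begin{equation}\label{eq:round}
\cS(h_m,t_m)-\frac{\varepsilon t_m^2}{2\lambda^2}\geq\cS(h_0,t_0)-\frac{\varepsilon t_0^2}{\lambda^2}.
\end{equation}

Put $\lambda_k=(3/2)^kT/\sigma$. Starting from $(h^{(0)},t^{(0)})=(g,T)$ and $f_j^{(0)}=f_j$, we construct data satisfying
\begin{equation}\label{eq:induct}
|df_j^{(k)}|_{h^{(k)}}\leq\frac{2^{-k}\sigma}{T},\qquad
\cS(h^{(k)},t^{(k)})-\frac{\varepsilon\,(t^{(k)})^2}{\lambda_k^2}\geq(1-\varepsilon)\sigma^2 .
\end{equation}
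Both inequalities hold for $k=0$. Given the data at stage $k$, perform one round with $\lambda=\lambda_k$ and $\chi_j=(4/3)^kf_j^{(k)}$. Set $f_j^{(k+1)}=(3/4)^ku_j$. Since $\lambda_{k+1}^2\geq2\lambda_k^2$, inequality \eqref{eq:round} gives \eqref{eq:induct} at stage $k+1$. Moreover,
\[
|f_j^{(k)}-f_j|\leq\frac1{10}\sum_{i\geq0}\Bigl(\frac34\Bigr)^i=\frac25 .
\]
We stop at the first $k$ with $2^{-k}\sigma/T\leq\eta$.

The number of steps depends only on $m$, $\eta$, $\sigma$ and $n$. Each step is given by the unique solution of \eqref{eq:pde}. Hence the construction is continuous and commutes with the isometries in $\Gamma$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We set
\[
C_n=4T(n)+4,\qquad r=C_n/\sigma,
\]
and fix $N$, $\iota$ and $c$ as in Section \ref{sec:filling} for this value of $r$. Let $Z$ be a free proper cocompact $\Gamma$-space, and let $\pi\colon Z\to N$ be a $\Gamma$-map.

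\subsection{Index pairing}

Consider families indexed by $z\in Z$ of admissible pairs $(h_z,t_z)$ and of smooth maps $\Phi_z\colon\tM\to P_r$ with $\Phi_z(x)\in\Delta_x$. We require them to be continuous in $z$ and equivariant for the diagonal action on $Z\times\tM$. Define
\[
\psi_z\colon\tM\to S_{\pi(z)},\qquad \psi_z(x)=c\bigl(\pi(z),\iota\Phi_z(x)\bigr).
\]
Locally uniformly in $z$, the map $\psi_z$ equals $\infty$ outside a compact set.

\begin{proposition}\label{prop:index}
There is $\eta_0=\eta_0(n,d,\sigma)>0$ with the following property. If $\cS(h_z,t_z)\geq\sigma^2/2$ and $|d\psi_z|_{h_z}\leq\eta_0$ for all $z\in Z$, then
\[
\pi^*\PD(\iota_*\Phi_*[D])=0\quad\text{in }KO^{-n}(Z/\Gamma).
\]
\end{proposition}

\begin{proof}
Represent the Thom class in $KO_{\mathrm{Spin}(d)}(S^d,\infty)$ by an equivariant $\Z/2$-graded Euclidean bundle $E$ with an odd self-adjoint equivariant endomorphism $U$ such that $U^2=1$ at $\infty$. Fix an invariant metric connection on $E$ that preserves the grading. The spin structure of $N$ transfers these data to each sphere $S_p$.

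By the definition of $\PD$, the class in question is a Kasparov product over $Z$. Its factors are the constant family $[D]$ and the pullback of $(E,U)$ by the maps $c(\pi(z),\iota\Phi(\cdot))$. Linear interpolation joins $g$ to $h_z$ through complete metrics, and it joins $\Phi$ to $\Phi_z$ within the simplices $\Delta_x$. So we may use the metrics $h_z$ and the maps $\psi_z$ instead.

The product is then the index of the Clifford-linear family of Callias-type operators
\[
\mathcal D_z=D_{h_z}^{\psi_z^*E}+1\,\widehat\otimes\,\psi_z^*U
\]
over the compact space $Z/\Gamma$; see \cite{Bun}. These operators are Fredholm, since outside a compact set $\psi_z^*U$ is parallel and has square $1$. We show that they are invertible.

Let $(h,t)$ be admissible and put $w=e^{-t/2}$. For a compactly supported Lipschitz function $k$, integration by parts gives $\int|dk|^2\geq-\int k^2\Delta w/w$. Therefore
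\begin{equation}\label{eq:spectral}
\int\bigl(4|dk|^2+\Sc_hk^2\bigr)\,d\mathrm{vol}_h\geq\int\cS(h,t)\,k^2\,d\mathrm{vol}_h .
\end{equation}
The curvature of $\psi_z^*E$ is bounded by $C|d\psi_z|^2$, and the covariant derivative of $\psi_z^*U$ is bounded by $C|d\psi_z|$. Here and below $C$ depends only on $n$ and $d$. Let $\phi$ be a compactly supported section. The Lichnerowicz formula, Kato's inequality and \eqref{eq:spectral} give
\[
\|\mathcal D_z\phi\|^2\geq\int\Bigl(|\nabla\phi|^2+\frac{\Sc_{h_z}}4|\phi|^2\Bigr)-C(\eta_0+\eta_0^2)\|\phi\|^2
\geq\Bigl(\frac{\sigma^2}{8}-C(\eta_0+\eta_0^2)\Bigr)\|\phi\|^2 .
\]
The metrics are complete, so the operators are essentially self-adjoint. For small $\eta_0$ the family is thus uniformly invertible, and its index is zero.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We construct families to which Proposition \ref{prop:index} applies.

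Since $r/2=(2T+2)/\sigma$, there are smooth functions $\chi_y\colon\tM\to[0,1]$, $y\in\Lambda$, such that $\chi_{\gamma y}=\chi_y\circ\gamma^{-1}$ and
\[
\chi_y=1\text{ on }B(y,1/\sigma),\qquad \operatorname{supp}\chi_y\subset B(y,r/2),\qquad |d\chi_y|_g\leq\sigma/T .
\]
Fix a smooth function $\kappa\colon\R\to[0,1]$ that vanishes on $(-\infty,2/5]$ and equals $1$ on $[3/5,\infty)$.

Cover $Z/\Gamma$ by finitely many evenly covered open sets $O_i$, each with a chosen relatively compact sheet $\widetilde O_i\subset Z$. If $z$ lies over $O_i$, let $\gamma_i(z)$ be the unique element of $\Gamma$ with $z\in\gamma_i(z)\widetilde O_i$. Choose a partition of unity $\theta_i$ subordinate to this cover. Choose also continuous functions $\theta_i^+\colon Z/\Gamma\to[0,1]$, supported in $O_i$ and equal to $1$ on the support of $\theta_i$. We regard both as invariant functions on $Z$.

The map $\iota$ is proper. Hence there is a compact set $K_i\subset\tM$ containing every point $x$ such that $\iota(\Delta_x)$ comes within distance $\rho$ of $\pi(\widetilde O_i)$. Let $\Lambda_i$ be the finite set of points of $\Lambda$ at distance at most $r$ from $K_i$.

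Order the finitely many pairs $(i,y)$ with $y\in\Lambda_i$, once and for all. For $z\in Z$ put
\[
f_{i,y}^z=\theta_i^+(z)\,\chi_{\gamma_i(z)y},
\]
with the value $0$ if $z$ does not lie over $O_i$. This list has a fixed length and is continuous in $z$. It is equivariant, since $\gamma_i(\gamma z)=\gamma\gamma_i(z)$. Given $\eta>0$, apply Proposition \ref{prop:stretch} to it. We obtain continuous equivariant families $(h_z,t_z)$ and $f'^{\,z}_{i,y}$ with
\[
\cS(h_z,t_z)\geq\frac{\sigma^2}2,\qquad |f'^{\,z}_{i,y}-f^z_{i,y}|\leq\frac25,\qquad |df'^{\,z}_{i,y}|_{h_z}\leq\eta .
\]

For $y\in\Lambda$ and $\theta_i(z)\neq0$, define
\[
b^z_{i,y}=\begin{cases}
\kappa\circ f'^{\,z}_{i,y_0}&\text{if }y=\gamma_i(z)y_0\text{ with }y_0\in\Lambda_i,\\
\kappa\circ\chi_y&\text{otherwise,}
\end{cases}
\qquad
b_y^z=\sum_i\theta_i(z)\,b^z_{i,y}.
\]
Whenever $\theta_i(z)\neq0$ we have $\theta_i^+(z)=1$. So in the first case $f'^{\,z}_{i,y_0}$ is within $2/5$ of $\chi_y$. It follows that $b_y^z$ equals $1$ on $B(y,1/\sigma)$ and is supported in $B(y,r/2)$. In particular $\sum_yb^z_y\geq1$, and
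\[
\Phi_z(x)=\frac{\sum_yb^z_y(x)\,[y]}{\sum_yb^z_y(x)}\in\Delta_x
\]
defines a continuous equivariant family of smooth maps to $P_r$.

Suppose that $\psi_z(x)\neq\infty$. Then $\iota(\Delta_x)$ comes within distance $\rho$ of $\pi(z)$. Thus $x\in\gamma_i(z)K_i$ for every $i$ with $\theta_i(z)\neq0$, and every vertex of $\Delta_x$ lies in $\gamma_i(z)\Lambda_i$. So only the first case in the definition of $b^z_{i,y}$ contributes near $x$. Hence
\[
|db^z_y|_{h_z}(x)\leq\eta\sup|\kappa'|\qquad\text{for all }y\in\Lambda .
\]
By cocompactness, the dimension of $P_r$ is finite and the derivatives of $\iota$ and $c$ are bounded. It follows that $|d\psi_z|_{h_z}\leq C'\eta$ at $x$, where $C'$ is independent of $\eta$, $z$ and $x$. The same bound holds on the closure of $\{\psi_z\neq\infty\}$, and $d\psi_z=0$ elsewhere.

Choose $\eta$ with $C'\eta\leq\eta_0$. Proposition \ref{prop:index} gives $\pi^*\PD(\iota_*\Phi_*[D])=0$. The scale $r$, and hence $N$, was fixed before $Z$ and $\pi$ were chosen. So Proposition \ref{prop:detect} applies, and $\iota_*\Phi_*[D]=0$. Since $\iota$ has a left inverse up to $\Gamma$-homotopy, we conclude that $\Phi_*[D]=0$.

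The remaining assertions follow from Lemma \ref{lem:consequences}, applied to the universal cover and to the trivial cover.
\end{proof}

\subsection{Existence of positive scalar curvature metrics}

We use two known existence theorems for a closed connected spin manifold $M^n$ with fundamental group $\Gamma$.

\begin{itemize}
\item[(E1)] If the Dirac class vanishes in $KO_n^\Gamma(\uE\Gamma)$, then $M$ stably admits positive scalar curvature. For torsion-free groups this is in Rosenberg--Stolz \cite{RS95}. In general it is the geometric part of Stolz's proof that injectivity of $\mu$ implies the stable conjecture; see \cite{St02} and \cite[Section 5]{RS01}.
\item[(E2)] If $n\geq5$ and the fundamental class vanishes in the connective group $ko_n(B\Gamma)$, then $M$ admits positive scalar curvature. This is due to Stolz and Jung; see \cite[Section 4]{RS01} and \cite{Fue}.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{cor}]
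(1) Suppose that $M\times\mathcal B^k$ has positive scalar curvature. By Theorem \ref{thm:main}, its Dirac class vanishes. This class is the image of the Dirac class of $M$ under Bott periodicity, so the latter vanishes too. The converse is (E1).

(2) The group $\Gamma$ is torsion free, so Theorem \ref{thm:main} gives necessity. For sufficiency, let $\mathcal C$ be the cofiber of $ko\to KO$. Its homotopy groups vanish in degrees above $-4$. The Atiyah--Hirzebruch spectral sequence for $\mathcal C_{n+1}(B\Gamma)$ therefore involves only the homology of $\Gamma$ in degrees at least $n+5$, which is zero. Hence $ko_n(B\Gamma)\to KO_n(B\Gamma)$ is injective, and (E2) applies.

(3) If $\mu$ is injective, the stable conjecture follows from (E1). Conversely, assume the stable conjecture, and let $\alpha\in KO_*(B\Gamma)$ satisfy $\mu(\alpha)=0$. By \cite{HH}, after a shift by Bott periodicity, $\alpha$ is represented by a closed spin manifold $M\to B\Gamma$ of dimension at least $5$. After surgery, $M$ is connected and $\pi_1(M)\to\Gamma$ is an isomorphism. The index of $M$ is $\mu(\alpha)=0$, so $M$ stably admits positive scalar curvature. By (1), $\alpha=0$.
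\end{proof}

\appendix

\section{Solvability of the stretching equation}

\begin{lemma}\label{lem:pde}
Let $(h,t)$ be admissible with $t\geq1$, and let $\chi\in C_b^\infty$. Then \eqref{eq:pde} has exactly one solution $u\in C_b^\infty$ with $\sup|u-\chi|<1/10$. The solution depends continuously on $(h,t,\chi)$ in $C_b^\infty$.
\end{lemma}

\begin{proof}
Write the equation as
\begin{equation}\label{eq:nondiv}
A^{ij}(du)\,\nabla_i\nabla_ju-\langle dt,V(du)\rangle=J(|du|)\,F(u-\chi,t),
\end{equation}
where
\[
A=\frac{\varphi}{s}\,(h^{-1}-\nu\otimes\nu)+\varphi'\,\nu\otimes\nu .
\]
The coefficients are smooth in $du$, and $A$ is uniformly positive on bounded sets of gradients.

The metric $h$ has bounded geometry, so the Omori--Yau maximum principle applies. For each $k\in C_b^\infty$ it gives a sequence of points along which $k\to\sup k$, $|dk|\to0$ and $\nabla^2k\leq o(1)$. Below, $o(1)$ refers to such a sequence.

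\emph{Uniqueness.} Let $u_1$ and $u_2$ be solutions, and apply the principle to $u_1-u_2$. Since $J\geq a$ and $F_x\geq1$, subtracting the equations gives $\sup(u_1-u_2)\leq0$. By symmetry, $u_1=u_2$.

For existence we replace $\chi$ by $\tau\chi$, with $0\leq\tau\leq1$. At $\tau=0$ the function $u=0$ is a solution. The constants below may depend on $a$, $h$, $t$ and $\chi$, but not on $\tau$ or $u$.

\emph{Height estimate.} Apply the principle to $u-\tau\chi$. Along the sequence, $du=\tau\,d\chi+o(1)$ and $\nabla^2u\leq\tau\nabla^2\chi+o(1)$. So the left side of \eqref{eq:nondiv} is at most $C+o(1)$. The function $t$ is bounded, and $\zeta(x)\to\infty$ as $x\to1/10$. Together with the same argument for the infimum, this gives $|u-\tau\chi|\leq x_1$ for a constant $x_1<1/10$. In particular, $|F_t|\leq C$.

\emph{Gradient estimate.} Apply the principle to $s^2/2$. Along the sequence, $\nabla^2u(\nabla u,\cdot)\to0$. Differentiate \eqref{eq:nondiv} in the direction $\nabla u$. All terms that arise from differentiating functions of $du$ are $o(1)$. By the Ricci identity,
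\[
A^{ij}u^l\nabla_l\nabla_i\nabla_ju
=A^{ij}\nabla_i\nabla_j\frac{s^2}{2}-A^{ij}\,\nabla_i\nabla^lu\,\nabla_j\nabla_lu-\frac{\varphi}{s}\Ric(\nabla u,\nabla u)\leq Cs+o(1).
\]
Since $|V|\leq1$, we also have $|\nabla^2t(\nabla u,V)|\leq Cs$. We obtain
\[
JF_x\bigl(s^2-\tau\langle du,d\chi\rangle\bigr)\leq Cs+o(1).
\]
As $JF_x\geq a$, this bounds $\sup s$.

\emph{Existence and continuity.} With these two estimates, the equation is uniformly elliptic with bounded right side. The interior $C^{1,\alpha}$ and Schauder estimates \cite[Chapters 6 and 13]{GT}, applied in charts of uniform size, bound all derivatives of $u$. So the set of $\tau$ for which a solution exists is closed.

The linearized operator is uniformly elliptic, has coefficients in $C_b^\infty$, and has zeroth order coefficient $-JF_x\leq-a$. It is an isomorphism $C_b^{l+2,\alpha}\to C_b^{l,\alpha}$ of uniform H\"older spaces for every $l$. Indeed, it is injective by the maximum principle. For surjectivity, solve Dirichlet problems on an exhaustion, use constants as barriers, and pass to the limit by the Schauder estimates. The implicit function theorem now shows that the set of $\tau$ is open, so there is a solution at $\tau=1$. Together with uniqueness, it also gives continuous dependence on $(h,t,\chi)$ in each H\"older norm.
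\end{proof}

\end{document}
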